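\documentclass[11pt]{article}

\usepackage[margin=1.1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\setenumerate[1]{label={(\alph{enumi})}}

\newcommand{\ALG}{\textit{ALG}}
\newcommand{\OPT}{\textit{OPT}}
\newcommand{\cost}{\textit{cost}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\En}{\mathcal{E}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}{Definition}

\title{Polylogarithmic Bounds for the Infinite Server Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the infinite server problem, requests in a metric space are served online from an unlimited supply of servers kept at one point. We show that on every metric space of aspect ratio $\Delta$ there is a deterministic algorithm with competitive ratio $O(\log^{12}\Delta)$. The bound depends neither on the number of points nor on the number of servers used by the optimum; the best previous bound of this kind was linear in $\Delta$. We also give a lower bound of $(\log\Delta)^{2-o(1)}$, which holds for randomized algorithms and on unweighted graphs; the previous lower bound was doubly logarithmic. In particular, the competitive ratio on layered graphs of depth $D$ is $(\log D)^{\Theta(1)}$, which answers a question of Coester, Koutsoupias and Lazos. The upper bound carries over to the $(h,k)$-server problem once $k/h$ is polylogarithmic in $\Delta$. Its proof uses no embedding into trees. The main tool is a pathwise estimate for the drift of a bounded supermartingale that is stable under uniformly small perturbations.
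\end{abstract}

\section{Introduction}

The $k$-server problem \cite{MMS88} asks how to move $k$ servers in a metric space so that each point of a request sequence is visited when it is requested. An online algorithm sees one request at a time, and the distance it travels is compared with that of an optimal offline solution. Deterministic algorithms lose a factor of $k$, even on uniform metrics. On those metrics, however, the loss drops to a constant if the online algorithm has twice as many servers as the optimum \cite{ST85}. How much extra servers help in general is the subject of the \emph{$(h,k)$-server problem}, in which $k$ online servers compete with $h\le k$ offline servers.

Coester, Koutsoupias and Lazos \cite{CKL} isolated this question in the \emph{infinite server problem}. Here both algorithms may use as many servers as they like, but must bring each of them from a designated point, the \emph{source}. The competitive ratio is now known to be unbounded on general metrics \cite{BBCJ20}, so the remaining question is how fast it grows. As the problem has no parameter $k$, the growth has to be measured against the metric. The natural measure is the \emph{aspect ratio} $\Delta$, the ratio of the largest to the smallest distance. For an unweighted graph this is its diameter.

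Sending a new server to every new point is $\Delta$-competitive. For layered graphs of depth $D$, which represent all unweighted graphs up to scaling, the algorithm Move Only Outwards has ratio $D-\frac12$, and it was asked in \cite{CKL} whether any algorithm does better for large $D$. In this paper we show that the true ratio is polylogarithmic.

\subsection{Previous Work}

The deterministic ratio of the $k$-server problem is at least $k$ \cite{MMS88}. The upper bound of $2k-1$ by Koutsoupias and Papadimitriou \cite{KP95} was recently improved to $k$ by Coester, Koutsoupias and Zbysi\'nski \cite{CKZ26}. For randomized algorithms, bounds polylogarithmic in $k$ and in the size or aspect ratio of the space were obtained in \cite{BBMN15,BCLLM18}. A recent preprint \cite{OAI26} gives $O(\log^2k)$ on all metrics, matching the lower bound of Bubeck, Coester and Rabani \cite{BCR23}. All of these bounds grow with the number of servers, so they give nothing for the infinite server problem.

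Bounds that do not grow with the number of servers are known for special spaces. Csirik et al.\ \cite{CINSW01} settled the uniform metric with a distant source. Bansal et al.\ \cite{BEJK17} treated weighted trees with a bounded number of levels, and their result extends to infinitely many servers \cite{CKL}. Buchbinder et al.\ \cite{BGMN19} gave a fractional algorithm for the $(h,2h)$-server problem on trees whose ratio is linear in the number of levels. Passing from trees to general metrics by an embedding costs a factor that grows with the number of points, and this number can be infinite even if $\Delta$ is small. To our knowledge, no bound of $o(\Delta)$ was known for general metrics or for layered graphs.

On the side of lower bounds, \cite{CKL} proved $3.146$ and showed that the infinite server problem is competitive on all metrics exactly if the $(h,k)$-server problem is $O(1)$-competitive as $k/h\to\infty$. Bienkowski, Byrka, Coester and Je\.z \cite{BBCJ20} refuted both statements with a bound of $\Omega(\log n)$ on weighted trees with $n$ levels. Their edge lengths shrink geometrically from level to level, so this bound is only doubly logarithmic in $\Delta$.

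\subsection{Our Results}

Our main result, stated in Section~\ref{sec:main}, is a deterministic $O(\log^{12}\Delta)$-competitive algorithm for every metric space of aspect ratio $\Delta$. It yields the same ratio for the $(h,k)$-server problem when $k/h$ is polylogarithmic in $\Delta$. On an $n$-vertex expander or hypercube, for example, the ratio and the augmentation are both $(\log\log n)^{O(1)}$ for all $h$.

In Section~\ref{sec:frac} we prove that a good fractional algorithm exists. Duality turns this into a statement about a Lipschitz family of supermartingales, one for each point of the space. The difficulty is that the offline algorithm chooses its moves with hindsight from arbitrarily many candidates, which rules out a union bound. We give a test that is applied to each point separately, such that any two nearby points that pass it have almost the same drift.

In Section~\ref{sec:round} we round any fractional algorithm to a deterministic one at a loss of $O(\log^3\Delta)$, again with no dependence on the number of points.

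Finally, in Section~\ref{sec:lower} we prove a lower bound of $\Omega(\log^2D/(\log\log D)^6)$ for randomized algorithms on layered graphs of depth $D$.

The exponents of the two bounds do not match. Moreover, the upper bound is an existence result and does not give an efficient algorithm.

\subsection{Preliminaries}

An instance consists of a metric space $(M,d)$, a source $s\in M$ holding infinitely many servers, and a finite sequence $\sigma$ of requests in $M\setminus\{s\}$. After each request some server must be at the requested point. We write $\ALG(\sigma)$ for the distance traveled by the servers of an algorithm and $\OPT(\sigma)$ for the offline optimum. An online algorithm is \emph{$\rho$-competitive} if $\ALG(\sigma)\le\rho\OPT(\sigma)+c$ for some constant $c$ and all $\sigma$, and \emph{strictly} so if $c=0$. For randomized algorithms the cost is taken in expectation and the adversary is oblivious. By postponing moves, every algorithm can be made \emph{lazy} at no extra cost, meaning that it only ever moves one server, and only to the current request.

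A \emph{layered graph of depth $D$} is a connected bipartite graph, possibly infinite, with unit edge lengths and with largest distance $D$ from the source. Its aspect ratio is at most $2D$.

We call $(M,s)$ \emph{$D$-normal} if $D\ge4$ is a power of two, all distances between distinct points lie in $[1,D]$, and every point other than $s$ has distance exactly $D$ from $s$. The reduction to such spaces uses the following result.

\begin{proposition}[{\cite[Section 5 of the arXiv version]{CKL}}, with $r=2$]\label{prop:rings}
For $i\in\mathbb Z$ let $M_i=\{s\}\cup\{p\in M\mid 2^i\le d(s,p)<2^{i+1}\}$. If the infinite server problem is strictly $\rho$-competitive on each $(M_i,s)$, then it is strictly $7\rho$-competitive on $(M,s)$.
\end{proposition}

We need fractional algorithms only for a finite space and a finite \emph{horizon} $n$, that is, for sequences of at most $n$ requests. A \emph{policy} is a deterministic online rule for moving a single server that starts at $s$. It sees each request before it moves and is not obliged to serve any. There are finitely many policies. A \emph{fractional algorithm} assigns a weight $\omega_\pi\ge0$ to each policy $\pi$ so that, after every request, the policies located at the requested point have total weight at least $1$. Its cost is $\sum_\pi\omega_\pi\cost(\pi,\sigma)$.

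\section{A Polylogarithmic Upper Bound}\label{sec:main}

The following theorem is the main result of the paper.

\begin{theorem}\label{thm:main}
On every metric space of aspect ratio at most $\Delta$, where $\Delta\ge2$, the infinite server problem has a deterministic strictly $O(\log^{12}\Delta)$-competitive algorithm.
\end{theorem}

It is a combination of two statements, which we prove in Sections~\ref{sec:frac} and~\ref{sec:round}. In both, the space is finite and $D$-normal, the horizon is finite, and the hidden constants are absolute.

\begin{theorem}\label{thm:frac}
There is a strictly $O(\log^9D)$-competitive fractional algorithm.
\end{theorem}

\begin{theorem}\label{thm:round}
For every fractional algorithm there is a deterministic online algorithm whose cost on each request sequence is larger by a factor of at most $O(\log^3D)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
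The two theorems give a strict ratio of $\rho=O(\log^{12}D)$ for finite $D$-normal spaces and finite horizons. We first remove the finiteness assumptions. A lazy algorithm is specified by saying, for every sequence, whether the last request is served by a new server or by the server of a given earlier request. The set of specifications is a product of finite sets and hence compact. Each constraint $\ALG(\sigma)\le\rho\OPT(\sigma)$ defines a closed subset. Finitely many constraints involve only a finite subspace and a finite horizon, so they can be satisfied together. Therefore all of them can.

Now scale a general space so that the infimum of its positive distances is $1$. The ring $M_i$ contains a point other than $s$ only if $0\le i\le\log_2\Delta$. Raising the distances from $s$ in $M_i$ to $D=2^{i+2}$ makes it $D$-normal and changes distances by a factor of at most $4$. The theorem follows from Proposition~\ref{prop:rings}.
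\end{proof}

Together with Theorem~\ref{thm:lower} below, this determines the order of growth on layered graphs.

\begin{corollary}
The worst-case competitive ratio of the infinite server problem on layered graphs of depth $D$ is $(\log D)^{\Theta(1)}$, for both deterministic and randomized algorithms.
\end{corollary}

A simple form of the restarting argument of \cite{CKL} transfers the upper bound to weak adversaries.

\begin{corollary}
There is $\rho=O(\log^{12}\Delta)$ such that on every metric space of aspect ratio at most $\Delta$, the $(h,k)$-server problem has a deterministic $2\rho$-competitive algorithm whenever $k\ge2\rho h$.
\end{corollary}
\begin{proof}
Add a virtual source whose distance from every point is the diameter $D$, and simulate a lazy strictly $\rho$-competitive infinite server algorithm. When it takes a server from the source, use a server that has not yet been used in the current phase. When it would need a $(k+1)$-st server, start a new phase and a new simulation with the current request. If $A$ is the simulated cost of a phase and $A^*$ is the cost of the $h$ offline servers in it, then $A\le\rho(hD+A^*)$. In every phase but the last we have $A\ge kD\ge2\rho hD$, and so $A\le2\rho A^*$. The last phase contributes an additive term of $\rho hD$.
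\end{proof}

\section{Fractional Algorithms}\label{sec:frac}

In this section we prove Theorem~\ref{thm:frac}. Throughout, let
\[
\ell=200\log_2D,\qquad \eta=1/\ell,\qquad L=300\,\ell^9 .
\]

\subsection{Reward Systems}

We begin by describing what a lower bound for fractional algorithms would have to look like.

\begin{definition}
A \emph{reward system} consists of a finite probability space with a filtration indexed by $0,\dots,H$, adapted requests $r_0,\dots,r_{H-1}$, and adapted $1$-Lipschitz functions $f_t\colon M\to[0,D]$ with $f_H=0$, such that for all points $p$ and all $t<H$,
\[
\lambda_t(p):=f_t(p)-\E_tf_{t+1}(p)\ge0\qquad\text{and}\qquad|f_{t+1}(p)-f_t(p)|\le1 .
\]
Here $\E_t$ is the conditional expectation at time $t$. We call $\lambda_t(p)$ the \emph{reward} at $p$, and $\E\sum_t\lambda_t(r_t)$ the \emph{value} of the system.
\end{definition}

The next lemma is an instance of linear programming duality for online algorithms, as in \cite{LR94}.

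\begin{lemma}\label{lem:dual}
If no fractional algorithm is strictly $\rho$-competitive, then some reward system has value greater than $\rho\,\E\,\OPT(r_0,\dots,r_{H-1})$.
\end{lemma}
\begin{proof}
Let $n$ be the horizon. It suffices to require competitiveness on sequences of length exactly $n$, because repeating the last request does not change $\OPT$. By Farkas' lemma there are $\alpha_\sigma\ge0$ for $1\le|\sigma|\le n$ and $\beta_\sigma\ge0$ for $|\sigma|=n$ such that $\sum\alpha_\sigma>\rho\sum\beta_\sigma\OPT(\sigma)$ and, for every policy $\pi$,
\[
\sum_{\sigma:\ \pi\text{ serves the last request of }\sigma}\alpha_\sigma\ \le\ \sum_\sigma\beta_\sigma\cost(\pi,\sigma).
\]
After increasing $\beta$ slightly and scaling, $\beta$ is a probability distribution with full support. Draw $r_1,\dots,r_n$ from it, and let $a_t$ be $\alpha_{r_1\dots r_t}$ divided by the probability of this prefix. Then $\E\sum a_t>\rho\,\E\,\OPT$. A policy that earns $a_t$ for serving $r_t$ and pays for its movement has expected profit at most $0$.

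Let $f_t(p)$ be the best expected profit from time $t$ on for a server that is at $p$ when $r_t$ is revealed. Thus $f_{n+1}=0$ and
\[
f_t(p)=\max_q\bigl(a_t\mathbf 1[q=r_t]-d(p,q)+\E_tf_{t+1}(q)\bigr).
\]
These functions are $1$-Lipschitz. Taking $q=p$ shows $f_t\ge0$, $\lambda_t\ge0$ and $\lambda_t(r_t)\ge a_t$. We always have $f_t(s)=0$, since otherwise a policy could make a profit by waiting at $s$ for a history with $f_t(s)>0$. Hence $f_t\le D$.

It remains to make the steps small. Replace the step from $t$ to $t+1$ by several steps, all with request $r_t$. In the first $D$ of them, $f$ decreases linearly from $f_t$ to $\E_tf_{t+1}$. In the others, $r_{t+1}$ is revealed gradually. We maintain its conditional distribution and let $f$ be the corresponding expectation of $f_{t+1}$. One step takes the first two outcomes with positive probabilities $z,z'$ and transfers probability $\min\{1/D,z,z'\}$ between them, in a direction chosen by a fair coin. This ends almost surely with a single outcome. Each step changes $f$ by at most $1$, and the value and $\OPT$ are unchanged. Finally, stop the process at time $H-D$, padding with $f=0$ if it ends earlier, and let $f$ decrease linearly to $0$ while the last request is repeated. This does not increase $\OPT$, and for large $H$ it loses arbitrarily little value.
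\end{proof}

From now on we fix a reward system. Time intervals are of the form $I=[t,u)$ with $u\le H$, and we write $\Lambda_p(I)=\sum_{v\in I}\lambda_v(p)$. For a stopping time $u\ge t$ we have
\begin{equation}\label{eq:stop}
\E_t\Lambda_p[t,u)=f_t(p)-\E_tf_u(p).
\end{equation}

\subsection{Comparing Nearby Points}

Fix a distance $\epsilon\ge1$ and let $T=L\epsilon$. The \emph{$\epsilon$-window} of $(p,t)$ is the shortest interval $[t,u)$ with $\Lambda_p[t,u)\ge T$, or $[t,H)$ if there is none. The reward at $p$ in this window is at most $T+1$. The following lemma is the core of the proof.

\begin{lemma}\label{lem:core}
There is a random set of pairs $(p,t)$, called \emph{$\epsilon$-good}, with the following properties.
\begin{enumerate}
\item Given the history up to time $t$, each pair $(p,t)$ is $\epsilon$-good with probability at least $1-25\eta$.
\item In every outcome, if $(p,t)$ and $(q,t')$ are $\epsilon$-good, $d(p,q)\le\epsilon$, and $I=[t',u)$ lies in both of their $\epsilon$-windows, then $\Lambda_q(I)\le\Lambda_p(I)+16\eta T$.
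\end{enumerate}
\end{lemma}

We will construct an estimate $C_p$ of $\Lambda_p$ that changes little when $p$ is replaced by any nearby point. A pair is good if its estimate is accurate and not too irregular. The estimate is the integral of a rate against a clock, and we construct the clock first. We use the parameters
\[
\kappa=D^{-5},\qquad\gamma=300\,\ell^4\epsilon,\qquad R=\ell^2\gamma,\qquad\text{so that}\quad T=\ell^3R .
\]

For a point $p$ and $1\le i\le\ell^2$, let $y^i_0(p)=f_0(p)$, and let $y^i_t(p)$ be the number in $[f_t(p)-i\epsilon,f_t(p)+i\epsilon]$ closest to $y^i_{t-1}(p)$. This lazy follower is known as the play operator; see \cite{GL13} for its variation-minimizing property. It stays in $[0,D]$ and its step $x^i_t(p)=|y^i_t(p)-y^i_{t-1}(p)|$ is at most $1$. We set $x^i_0(p)=0$. Let $w_i$ be proportional to $(1+\eta)^i$ with $\sum_iw_i=1$, and note that $w_1\le(1+\eta)^{1-\ell^2}\le\kappa$. The clock of $p$ advances at time $t$ by
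\[
b_t(p)=\sum_iw_ix^i_t(p)\le1 .
\]
We write $X^i_p(I)$ and $B_p(I)$ for the sums of $x^i_t(p)$ and $b_t(p)$ over $t\in I$.

\begin{lemma}\label{lem:clock}
We have $\E_tX^i_p[t,H)\le2D^2$. If $d(p,q)\le\epsilon$, then for every interval $I$,
\[
B_q(I)\le(1+\eta)B_p(I)+2\epsilon+\kappa X^1_q(I).
\]
\end{lemma}
\begin{proof}
For the first claim we drop $p$ and $i$ from the notation. Let $\Psi_v=f_vy_v-y_v^2/2$. The follower moves only towards $f_v$, and then ends at distance $i\epsilon\ge1$ from it. Hence
\[
x_v\le(f_v-y_v)(y_v-y_{v-1})\le\Psi_v-\Psi_{v-1}+y_{v-1}(f_{v-1}-f_v).
\]
Sum over $v>t$. We have $\Psi_H-\Psi_t\le D^2/2$, and the last terms have total expectation at most $D\,\E_t\Lambda[t,H)\le D^2$. Adding $x_t\le1$ gives the claim.

For the second claim let $y=y^i(p)$ and $z=y^{i+1}(q)$. The corresponding endpoints of their two intervals differ by at most $2\epsilon$, so $|y_v-z_v|\le2\epsilon$ by induction. The interval of $z_v$ contains $y_v$, so $z$ moves towards $y_v$ without passing it. Thus
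\[
|z_v-z_{v-1}|=|z_{v-1}-y_v|-|z_v-y_v|\le|y_v-y_{v-1}|+|z_{v-1}-y_{v-1}|-|z_v-y_v| .
\]
Summing gives $X^{i+1}_q(I)\le X^i_p(I)+2\epsilon$. Multiply by $w_{i+1}=(1+\eta)w_i$, sum over $i$, and add $w_1X^1_q(I)$.
\end{proof}

Next we define the rate. Let $\varphi(z)=\kappa e^{\eta z/\gamma}$. For each point $p$, define an adapted process backwards in time by $V_H(p)=0$ and
\begin{equation}\label{eq:V}
V_t(p)+b_t(p)\,\varphi(V_t(p))=\lambda_t(p)+\E_tV_{t+1}(p).
\end{equation}
The left side is an increasing bijection of $\mathbb R$ as a function of $V_t(p)$, so there is a unique solution. Our estimate is
\[
C_p(I)=\sum_{t\in I}b_t(p)\,\varphi(V_t(p)).
\]
By \eqref{eq:V}, for fixed $t$ the process
\begin{equation}\label{eq:mart}
V_u(p)-V_t(p)+\Lambda_p[t,u)-C_p[t,u),\qquad u\ge t,
\end{equation}
is a martingale. Thus $V_t(p)$ is the expected amount by which the estimate will fall short in the future. The next lemma shows that it stays small.

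\begin{lemma}\label{lem:V}
We have $|V_t(p)|\le R$ and $\varphi(V_t(p))\le21$. For stopping times $t=\tau_0\le\tau_1\le\dots\le\tau_k=u$,
\[
\E_t\sum_i\bigl(V_{\tau_{i+1}}(p)-V_{\tau_i}(p)\bigr)^2\le5R^2+4R\,\E_tC_p[t,u).
\]
\end{lemma}
\begin{proof}
We drop $p$. Let $\bar y_t=\sum_iw_iy^i_t$ and
\[
U_t=\ell\gamma\bigl(\ln(1/\kappa)+2\bigr)+f_t-\bar y_t-b_t .
\]
Both $|f_t-\bar y_t|$ and $b_t$ are at most $\ell\gamma$, so $1\le\varphi(U_t)\le e^3$ and $0\le U_t\le R$. Since $\bar y_{t+1}+b_{t+1}\ge\bar y_t$,
\[
\lambda_t+\E_tU_{t+1}\le U_t+b_t\le U_t+b_t\varphi(U_t).
\]
Backward induction in \eqref{eq:V} gives $V_t\le U_t$. Similarly, $U'_t=-\kappa\,\E_tB[t,H)$ satisfies $U'_t+b_t\varphi(U'_t)\le\E_tU'_{t+1}$, so $V_t\ge U'_t\ge-2\kappa D^2\ge-R$.

For the last claim, write
\[
(V_{\tau_{i+1}}-V_{\tau_i})^2=V_{\tau_{i+1}}^2-V_{\tau_i}^2-2V_{\tau_i}(V_{\tau_{i+1}}-V_{\tau_i}).
\]
By \eqref{eq:mart}, the sum has expectation at most $R^2+2R\,\E_t(\Lambda+C)[t,u)$, and also $\E_t\Lambda[t,u)\le\E_tC[t,u)+2R$.
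\end{proof}

To compare two estimates we cut time into pieces on which the rate is nearly constant. Given $q$ and $I$, scan $I$ from the left and start a new piece whenever $V(q)$ differs by more than $\gamma$ from its value at the start of the current piece. Let $N_q(I)$ be the number of pieces and define the error term
\[
Z_q(I)=42\,\epsilon N_q(I)+21\,\kappa X^1_q(I).
\]
It can only grow when $I$ is extended to the right. For a stopping time $u$, Lemma~\ref{lem:V} gives $\E_tN_q[t,u)\le6\ell^4(1+\E_tC_q[t,u)/R)$. With Lemma~\ref{lem:clock} and $42\kappa D^2\le\epsilon$, we get
\begin{equation}\label{eq:Z}
\E_tZ_q[t,u)\le\gamma+\eta^2\,\E_tC_q[t,u).
\end{equation}

\begin{lemma}\label{lem:stable}
If $d(p,q)\le\epsilon$, then $C_q(I)\le e^{10\eta}C_p(I)+Z_q(I)$ in every outcome and for every interval $I$.
\end{lemma}
\begin{proof}
We first show that for every real $a$,
\begin{equation}\label{eq:compare}
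V(q)\le V(p)+a\gamma\ \text{ on }I\quad\Longrightarrow\quad C_q(I)\le e^{(a+3)\eta}C_p(I)+Z_q(I).
\end{equation}
Consider a piece $P$, and let $\varphi^*\le21$ be the maximum of $\varphi(V(q))$ on it. Then $\varphi(V(p))\ge e^{-(a+2)\eta}\varphi^*$ on $P$. By Lemma~\ref{lem:clock},
\[
C_q(P)\le\varphi^*B_q(P)\le e^{(a+3)\eta}C_p(P)+21\bigl(2\epsilon+\kappa X^1_q(P)\bigr).
\]
Summing over the pieces proves \eqref{eq:compare}.

It now suffices to show $|V_t(p)-V_t(q)|\le7\gamma$ for all $t$. By symmetry we only bound $V_t(p)-V_t(q)$. Let $u\ge t$ be the first time with $V_u(p)-V_u(q)\le4\gamma$, which exists since $V_H=0$, and let $I=[t,u)$. By \eqref{eq:compare} with $a=-4$ and by \eqref{eq:Z},
\[
(1-\eta^2)\,\E_tC_q(I)\le e^{-\eta}\,\E_tC_p(I)+\gamma .
\]
As $e^{-\eta}\le1-\eta^2$, this gives $\E_tC_q(I)\le\E_tC_p(I)+2\gamma$. By \eqref{eq:stop} we have $\E_t\Lambda_p(I)\le\E_t\Lambda_q(I)+2\epsilon$. Applying \eqref{eq:mart} to both points yields $V_t(p)-V_t(q)\le4\gamma+2\epsilon+2\gamma\le7\gamma$.
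\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:core}]
Let $W$ be the window of $(p,t)$. Call $(p,t)$ $\epsilon$-good if $Z_p(W)\le\eta T$ and $|\Lambda_p(I)-C_p(I)|\le\eta T$ for every initial segment $I$ of $W$.

By \eqref{eq:mart} we have $\E_tC_p(W)\le T+1+2R$. So \eqref{eq:Z} gives $\E_tZ_p(W)\le2\eta^2T$, and the first condition fails with probability at most $2\eta$. If the second condition fails, then the martingale \eqref{eq:mart} reaches absolute value $\eta T-2R\ge\eta T/2$ by the end of $W$. Its increments are $V_{v+1}-\E_vV_{v+1}$, so by Lemma~\ref{lem:V} its second moment at the end of $W$ is at most $5R^2+4R(T+1+2R)\le5RT$. By Doob's maximal inequality, the second condition fails with probability at most $20R/(\eta^2T)=20\eta$. This proves (a).

In (b), $I$ is an initial segment of the window of $(q,t')$ and a difference of two initial segments of the window of $(p,t)$. By Lemma~\ref{lem:stable},
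\[
\Lambda_q(I)\le C_q(I)+\eta T\le e^{10\eta}\bigl(\Lambda_p(I)+2\eta T\bigr)+2\eta T\le\Lambda_p(I)+16\eta T,
\]
where we used $\Lambda_p(I)\le T+1$ and $\eta\le1/400$.
\end{proof}

\subsection{Following an Offline Server}

We now apply Lemma~\ref{lem:core} at all scales along the path of one offline server. Together with Lemma~\ref{lem:dual}, the next lemma proves Theorem~\ref{thm:frac} with ratio $2L$.

\begin{lemma}
The value of a reward system is at most $2L\,\E\,\OPT(r_0,\dots,r_{H-1})$.
\end{lemma}
\begin{proof}
Let $J=\log_2D$. Call a time $t$ \emph{good} if $(r_t,t)$ is $2^j$-good for $j=1,\dots,J$ and $\Lambda_{r_t}[t,H)\le10D$. Given the history up to $t$, this fails with probability at most $25\eta J+1/10<1/2$. Since $\lambda_t(r_t)$ is determined by this history, the good times account for at least half of the value.

Fix an outcome and a server of the optimal solution that travels a total distance $c\ge D$. Let $G$ be the set of good times at which it serves the request. It suffices to show that $\sum_{t\in G}\lambda_t(r_t)\le Lc$.

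We may assume $G\neq\emptyset$. We cover $G$ by nested intervals, called \emph{blocks}. Each block starts at some $t\in G$, and $r_t$ is its \emph{leader}. The only block of level $J$ is $[\min G,H)$. For $0\le j<J$, the blocks of level $j$ inside a block of level $j+1$ are formed from left to right. A block starts at the first $t\in G$ not yet covered, and its right endpoint is the earliest of
\begin{itemize}
\item the end of the $2^j$-window of $(r_t,t)$,
\item the first later $u\in G$ with $d(r_t,r_u)\ge2^j$,
\item the end of the enclosing block.
\end{itemize}
For every $j\le J$, a block of level $j$ that starts at $t$ lies in the $2^j$-window of $(r_t,t)$, and its requests at times in $G$ are within distance $2^j$ of the leader.

Let $n_j$ be the number of blocks of level $j$. Let $S_j$ be the sum, over these blocks, of the reward at the leader during the block, and let $S=\max_jS_j$. In a block of level $0$, all requests at times in $G$ are at the leader itself. So it is enough to show $S\le Lc$.

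Counting blocks by the reason for which they end gives $n_j\le S_j/(L2^j)+c/2^j+n_{j+1}$. Hence $z_j=L2^jn_j$ satisfies $z_j\le S+Lc+z_{j+1}/2$. Since $z_J=LD\le Lc$, we get $z_j\le2(S+Lc)$ for all $j$.

On the other hand, apply Lemma~\ref{lem:core}(b) with $\epsilon=2^{j+1}$ to each block of level $j$ and its enclosing block. The blocks of level $j$ are disjoint and rewards are nonnegative, so
\[
S_j\le S_{j+1}+16\eta L2^{j+1}n_j=S_{j+1}+32\eta z_j .
\]
As $S_J\le10D$, we obtain $S\le10D+64\eta J(S+Lc)\le10c+\frac13(S+Lc)$, and thus $S\le Lc$.
\end{proof}

\section{Reduction to Fractional Algorithms}\label{sec:round}

In this section we prove Theorem~\ref{thm:round}. We refer to the policies of the fractional algorithm as \emph{particles}, write $\omega_x$ for the weight of particle $x$, and write $\cost$ for the fractional cost.

The deterministic algorithm keeps its servers at \emph{hubs}, which are places with much weight nearby. A hub may gain weight in tiny amounts from many other hubs, none of which has a whole server to spare. We therefore join the hubs by a network that can absorb rounding errors, and use its electrical energy in the potential. Electrical networks were used for server problems in \cite{CDRS93,Huang26}, in the analysis of memoryless algorithms.

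\subsection{Hubs}

Let $R_j=100^j/10$, let $J=O(\log D)$ be minimal with $R_J\ge D$, and let $m_g=800^g$. A hub is a point of $M\setminus\{s\}$ together with a \emph{type} $(j,g)$, where $0\le g\le j<J$. We call $j$ its \emph{level}. Each type has two thresholds:
\[
(\theta^+,\theta^-)=\Bigl(1-\frac j{2J},\,1-\frac{j+1}{2J}\Bigr)\ \text{ if }g=0,\qquad
(\theta^+,\theta^-)=\Bigl(m_g,\,\frac{m_g}2\Bigr)\ \text{ if }g\ge1 .
\]
In both cases $\theta^-\ge m_g/2$. For each type separately we maintain a set of open hubs, and each particle is a \emph{client} of at most one of them. In the following rules, and whenever we speak of the weight near a point, particles at the source are regarded as infinitely far away. Writing $R=R_j$, the invariants for a type are:
\begin{enumerate}[label=(H\arabic*)]
\item Distinct hubs are more than $5R$ apart.
\item If the weight within $R$ of a point $p\ne s$ is at least $\theta^+$, then there is a hub within $5R$ of $p$.
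\item A particle within $2R$ of a hub is a client of that hub. A particle within $6R$ of a hub is a client of some hub. Clients are within $7R$ of their hub.
\item The clients of each hub $h$ have total weight $W(h)\ge\theta^-$.
\end{enumerate}
Initially there are no hubs. After the particles have moved, we repeatedly perform the first applicable operation among the following. If a particle violates (H3), we \emph{correct} it: it becomes a client of the nearest hub if that is within $6R$, and of none otherwise. If a point violates (H2), we open a hub there. If a hub violates (H4), we close it and \emph{release} its clients. The process terminates, because a hub is never closed in the update in which it is opened. Corrections and releases are called \emph{changes} of the particle.

\begin{lemma}\label{lem:changes}
The sum of $\omega_xR_j$ over all changes of all particles $x$ in all types $(j,g)$ is $O(J^2)\,\cost$.
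\end{lemma}
\begin{proof}
Fix a type, and note that a move to or from the source has length $D>R$. Between the opening and the closing of a hub, particles of weight at least $\theta^+-\theta^-$ go from within $R$ of it to beyond $2R$. Charge their movement from the opening until they first get beyond $2R$. By (H1), no movement is charged by two hubs. So the total released weight is at most $\frac{\theta^-}{\theta^+-\theta^-}\cdot\frac{\cost}R$. This is $O(J\,\cost/R)$ for $g=0$ and $O(\cost/R)$ otherwise.

Next consider a period in which a particle is not released and travels less than $R$. It is corrected at most three times. Indeed, one of the first two corrections gives it a hub within $6R$. A further correction can only give it a hub within $2R$, and after that (H1) excludes any more. A particle with any change has left the source and so has traveled more than $R$. Thus the total weight of corrections is at most a constant times the released weight, plus $O(\cost/R)$. The lemma follows because there are $J$ types with $g=0$ and at most $J^2$ others.
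\end{proof}

We add a \emph{root} of level $J$, located at the source. It acts as the only hub of every type $(J,g)$, and all particles are its clients. The open hubs and the root are called \emph{nodes}. For distinct nodes $u,v$ of levels $i,j$ let
\[
\delta(u,v)=d(u,v)+R_i+R_j .
\]
The same formula defines a metric on the root and all possible hubs, open or not.

Invariants (H2) and (H3) have the following consequence.
\begin{equation}\label{eq:covered}
\parbox{0.86\textwidth}{If the weight within $R_j$ of a point is at least the threshold $\theta^+$ of type $(j,g)$, then every particle within $R_j$ of that point has a hub of this type.}
\end{equation}
By (H4) and the choice of thresholds, a particle with a hub of type $(j,g)$ therefore also has one of type $(j+1,0)$. The \emph{home} of a particle is its hub of type $(j,0)$ for the smallest possible $j\le J$.

\subsection{A Network of Small Resistance}

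Let $K$ be a large absolute constant. The network has two kinds of weighted edges.
\begin{itemize}
\item If particle $x$ has a hub of type $(j,g)$ with $j<J$, then it contributes edges of weight $K2^{-g}\omega_x$ from this hub to its hub of type $(j+1,0)$ and to its hub of type $(j+1,g+1)$, if it has one.
\item Suppose that, at the end of an update, two hubs of type $(j,g)$ are within $16R_j$ of each other and the weight within $R_{j+1}$ of one of them is less than $m_{g+1}$. Then they are joined by a \emph{horizontal} edge of weight $K2^{-g}m_g/800$, unless they already are. This edge remains until one of them closes.
\end{itemize}
When a horizontal edge is inserted, all hubs of its type within $16R_j$ of either endpoint have their clients in the ball of radius $R_{j+1}$ just mentioned. So there are fewer than $1600$ such hubs. Hence the horizontal edges at a hub $h$ of type $(j,g)$ always have total weight at most $4K2^{-g}W(h)$. The edges from $h$ to level $j+1$ have total weight at most $2K2^{-g}W(h)$, and so do those to level $j-1$. Thus the weighted degree of a hub other than the root satisfies
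\begin{equation}\label{eq:degree}
\deg(h)\le8K2^{-g}W(h).
\end{equation}
The \emph{energy} of a function $\psi$ on the nodes is
\[
\En(\psi)=\sum_{e=uv}w_e\,\frac{(\psi(u)-\psi(v))^2}{\delta(u,v)},
\]
where $w_e$ is the weight of edge $e$. The next lemma says that effective resistances are at most distances. Its proof is a ball-growing argument in the spirit of \cite{AP90}.

\begin{lemma}\label{lem:resistance}
If $K$ is large enough, then $(\psi(u)-\psi(v))^2\le\delta(u,v)\,\En(\psi)$ for all $\psi$ and all nodes $u,v$.
\end{lemma}
\begin{proof}
Let $\beta_{j,g}=\sqrt{R_j\En(\psi)/(K400^g)}$. Along a horizontal edge of type $(j,g)$, the function $\psi$ changes by $O(\beta_{j,g})$. Now let $h$ be a hub of type $(j,g)$ with $j<J$, and let $P$ be one of the types $(j+1,0)$ and $(j+1,g+1)$. If all clients of $h$ have a hub of type $P$, then the edges from $h$ to these hubs have total weight at least $K400^g/2$ and length $O(R_j)$. So along one of them $\psi$ changes by $O(\beta_{j,g})$. We call following this edge \emph{climbing} to type $P$. It covers a $d$-distance of at most $7R_j+7R_{j+1}$.

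Let $u\ne v$, and let $i$ be minimal with $R_i\ge\delta(u,v)$, or $i=J$ if $R_J<\delta(u,v)$. Then $R_i\le100\,\delta(u,v)$. From both $u$ and $v$, climb through types with $g=0$ up to level $i$. This changes $\psi$ by $O(\beta_{i,0})$ and ends at two hubs of type $(i,0)$ within $16R_i$ of each other.

Suppose we are at distinct hubs $h,h'$ of type $(j,g)$ within $16R_j$ of each other. If the weight within $R_{j+1}$ of $h$ is less than $m_{g+1}$, then they are joined by a horizontal edge and we stop. Otherwise, since all clients of both lie within $23R_j$ of $h$, both can climb to type $(j+1,g+1)$ by \eqref{eq:covered}. The new hubs are within $30R_j+14R_{j+1}\le16R_{j+1}$ of each other. We also stop if the two hubs coincide, which happens at level $J$ at the latest. Since $\beta_{j+1,g+1}=\beta_{j,g}/2$, the total change of $\psi$ is $O(\beta_{i,0})=O\bigl(\sqrt{\delta(u,v)\En(\psi)/K}\bigr)$.
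\end{proof}

\subsection{Moving the Servers}

Each particle $x$ distributes a total amount of $20KJ\omega_x$ over the nodes. It puts $10K2^{-g}\omega_x$ on each of its hubs of type $(j,g)$ with $j<J$, and the remainder on its home. The total amount $\nu(h)$ on a hub is its \emph{target}. By \eqref{eq:degree} we have $\deg(h)\le0.8\,\nu(h)$. Let $S(h)$ be the number of servers that the algorithm keeps at $h$; all other servers are at the root. The potential is
\[
\Phi=\max_f\Bigl(\sum_{h\ne\text{root}}f(h)\bigl(\nu(h)-S(h)\bigr)-\frac12\En(f)\Bigr),
\]
where $f$ ranges over the functions on the nodes that vanish at the root and are $1$-Lipschitz for $\delta$. It is nonnegative and initially zero.

After each request, the algorithm updates the hubs and the network. It moves the servers of each closed hub to the $\delta$-nearest node. Then, as long as possible, it moves a server from some node $v$ to some other node $u$ so that $\Phi$ decreases by at least $\delta(u,v)/2$. We call this \emph{balancing}. It ends after finitely many moves.

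\begin{lemma}\label{lem:balance}
After balancing, every hub $h$ other than the root satisfies $0<S(h)\le2\nu(h)$.
\end{lemma}
\begin{proof}
Let $f$ attain the maximum in $\Phi$. The partial derivative of the objective in $f(h)$ differs from $\nu(h)-S(h)$ by at most $\deg(h)\le0.8\,\nu(h)$. If no Lipschitz constraint is tight, then all these derivatives vanish and the claim follows.

So suppose $f(u)-f(v)=\delta(u,v)$ for some $u\neq v$. No other node $w$ has $f(v)-f(w)=\delta(v,w)$, because $\delta(u,w)<\delta(u,v)+\delta(v,w)$. Thus, unless $v$ is the root, it is feasible to increase $f(v)$, and optimality gives $S(v)\ge0.2\,\nu(v)>0$. In either case there is a server at $v$.

For any feasible $f+\psi$, the objective is at most $\Phi-\En(\psi)/2$, since it is quadratic and maximized at $f$ over a convex set. After moving a server from $v$ to $u$, the objective at $f+\psi$ is therefore at most
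\[
\Phi-\frac{\En(\psi)}2-\delta(u,v)+|\psi(u)-\psi(v)|\le\Phi-\frac{\delta(u,v)}2,
\]
by Lemma~\ref{lem:resistance}. So balancing had not finished.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:round}]
The requested point carries weight at least $1$. Since $5R_0<1$, by (H2) it is a hub of type $(0,0)$, and by Lemma~\ref{lem:balance} it has a server.

Balancing costs at most twice the total increase of $\Phi$ in the other steps. Lipschitz functions extend to all possible hubs, so we may think of the maximum in $\Phi$ as taken over a fixed set. Hence transporting target or servers raises $\Phi$ by at most the $\delta$-cost of the transport. Deleting an edge $e=uv$ raises $\Phi$ by at most $w_e\delta(u,v)/2$, and inserting an edge does not raise it.

Consider one update. Let $\Gamma_x$ be the distance moved by particle $x$, plus $R_j$ for each of its changes at level $j$. Its old and new home are at $\delta$-distance $O(\Gamma_x)$: if they differ and $j$ is the larger of their levels, then $x$ had a change in type $(j,0)$ or $(j-1,0)$. Moreover, at any time a hub of $x$ of level $j$ is at $\delta$-distance $O(R_j)$ from the home of $x$, since the home has level at most $j+1$. We can now bound each contribution.
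\begin{itemize}
\item The amount distributed by $x$ can be transported to its new places, via the two homes, at cost $O(J\omega_x\Gamma_x)$.
\item The deleted edges of $x$ have total weight $O(J\omega_x)$ and length $O(\Gamma_x)$ each.
\item A hub $h$ that closes held $O(JW(h))$ servers by Lemma~\ref{lem:balance}, and its horizontal edges had total weight $O(W(h))$. Every former client $x$ had a change in the type of $h$. So the lengths of these edges and the distance to the nearest node are $O(\Gamma_x)$ for each such $x$.
\end{itemize}
In the last item, each client $x$ is charged for twice the amount it put on $h$, which covers the servers, and for edge weight $4K2^{-g}\omega_x$. Over all hubs of $x$, these charges add up to $O(J\omega_x)$. Thus both the increase of $\Phi$ and the cost outside of balancing are $O(J)\sum_x\omega_x\Gamma_x$. By Lemma~\ref{lem:changes}, the sum over all updates is $O(J^3)\,\cost$.
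\end{proof}

\section{A Lower Bound for Layered Graphs}\label{sec:lower}

The following theorem shows that the exponent in Theorem~\ref{thm:main} cannot be reduced below $2$.

\begin{theorem}\label{thm:lower}
For every sufficiently large $D$ there is a layered graph of depth $D$ on which every randomized algorithm for the infinite server problem has competitive ratio $\Omega(\log^2D/(\log\log D)^6)$.
\end{theorem}

As in \cite{BCR23}, the offline algorithm gains a little from random fluctuations on each of many scales. Our space is a torus with the maximum norm, and requests are biased by a random sign in each coordinate. The offline servers drift slowly in many coordinates at once, for the price of one, so that they are slightly biased in the right direction when a sign is revealed.

\subsection{The Requests}

Let $n$ be a large odd integer and $c_0>0$ a small absolute constant. Define
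\[
q=\Bigl\lfloor\frac n{20\ln n}\Bigr\rfloor,\qquad m=\Bigl\lfloor\frac{c_0n}{\ln^3n}\Bigr\rfloor,\qquad a=2n^2+\frac{n-1}2,\qquad R_j=qm\,a^j .
\]
Consider a complete tree of height $n$ in which the children of each inner node are numbered $4n^2,\dots,2,1$ from left to right. An inner node $v$ of height $j$ has a coordinate $x_v$ on the cycle $\mathbb Z/4R_j\mathbb Z$, with angle $\theta_v=2\pi x_v/(4R_j)$. Let $X$ be the product of these cycles with the maximum metric, and let $w$ be the probability distribution on $X$ proportional to $\prod_ve^{\cos\theta_v}$.

Replace each $x\in X$ by a \emph{cloud} of $\lceil Yw(x)\rceil$ points at mutual distance $1$, where $Y$ is sufficiently large in terms of $n$. Add a source at distance $D_0=2R_n$ from all points. All distances are integers and at most $D_0$.

Each inner node gets an independent uniform sign $\xi_v\in\{-1,1\}$. Let
\[
b(\theta)=n^2(2+\sin\theta),\qquad\alpha_i(\theta)=\min\Bigl\{1,\Bigl(1+\frac{b(\theta)-i}n\Bigr)^+\Bigr\}.
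\]
Then $\alpha_i(\theta)=1$ exactly if $i\le b(\theta)$, and $\sum_i\alpha_i(\theta)=a+n^2\sin\theta$. For a leaf $t$, let $W_t(x)$ be the product of $\alpha_i(\xi_v\theta_v)$ over its ancestors $v$, where $i$ is the number of the child of $v$ that leads to $t$. Let $A_t=\{x\mid W_t(x)=1\}$.

The leaves are processed from left to right. For leaf $t$ there are $R_0$ \emph{rounds}, and each round requests every point of the clouds in $A_t$ once. The number of requests is at least
\[
Q=YR_0\sum_tw(A_t),
\]
which does not depend on the signs. Under $w$, the mean of $\lfloor b(\xi_v\theta_v)\rfloor$ is at least $2n^2-1$, and $(2n^2-1)^j\ge a^j/2$ for $j\le n$. Hence $Q\ge YR_n/2$.

\subsection{The Online and Offline Cost}

The first lemma says that an online algorithm pays a constant per request.

\begin{lemma}\label{lem:online}
Every online algorithm has expected cost at least $Q/5$.
\end{lemma}
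\begin{proof}
Reveal $\xi_v$ to the algorithm when the first leaf below $v$ starts. Let $F(x)$ be the conditional expectation of the sum of $W_t(x)$ over all unfinished rounds. We can compute it along the path to the current leaf. Let $F_0$ be the number of unfinished rounds of this leaf. If the path goes from node $v$ of height $j$ to its child $i$, let
\[
F_j=R_{j-1}\sum_{i'<i}\alpha_{i'}+\alpha_iF_{j-1},
\]
with all $\alpha$ evaluated at $\xi_v\theta_v$. Then $F=F_n$, since at an unrevealed node the sum of the $\alpha_i$ has mean $a$. By induction, $F_j\le3R_j$.

Regard the coordinates as real numbers. At most $n(1-\alpha_i)$ indices $i'<i$ satisfy $b<i'<b+n$. So the derivative of $F_j$ with respect to $b$ is at most $R_{j-1}(1-\alpha_i+3/n)$ almost everywhere. Also $|db/dx_v|\le1/R_{j-1}$. Therefore
\[
\|\nabla F_j\|_1\le1-\alpha_i+3/n+\alpha_i\|\nabla F_{j-1}\|_1,
\]
which gives $\|\nabla F_j\|_1\le1+3j/n$. Thus $F$ is $4$-Lipschitz on $X$.

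Give a point of cloud $x$ the value $F(x)-1$ if it has already been served in the current round, and $F(x)$ otherwise. Give the source the value $0$. These values are nonnegative and $5$-Lipschitz. Consider their sum over the online servers, which starts at $0$. A move raises it by at most five times its cost, and each served request lowers it by at least $1$. Finishing a round does not raise it, and revealing a sign does not change it in expectation. The lemma follows.
\end{proof}

The offline algorithm saves a factor of $R_0$.

\begin{lemma}\label{lem:offline}
For every choice of signs, $\OPT=O(Q/R_0)$.
\end{lemma}
\begin{proof}
By reflecting coordinates we may assume that all signs are $1$. Let $\bar s$ be the vector with entry $\bar s_j=4ma^j$ at each node of height $j$. Each entry corresponds to the angle $\epsilon=2\pi/q$. For every $z\in X$ we use $\lceil Y\kappa\,w(z-\bar s)\rceil$ servers with \emph{label} $z$, where $\kappa$ is chosen below. In addition, each cloud gets one spare server. Rounding up and placing the spare servers cost an amount bounded independently of $Y$, which we ignore.

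Fix a server with label $z$. A leaf $t$ is \emph{active} if $z\in A_t$, and an inner node $v$ is active if the number $N_v$ of active leaves below it is positive. The active children of an active node $v$ are those numbered $1,\dots,\lfloor b\rfloor$, where $b$ is evaluated at the angle of $z_v$. At the start of an active leaf $t$, the server moves to cloud $z-\bar s+s$, where the shift $s$ is defined as follows. For each ancestor $v$ of $t$, of height $j$, let $\phi$ be the fraction of the active leaves below $v$ that precede $t$. Set $s_v=\bar s_j$. The siblings $i$ places to the right and $i$ places to the left of $v$ get, respectively,
\[
\Bigl\lfloor\bar s_j\Bigl(1-\frac{i-\phi}m\Bigr)^+\Bigr\rfloor\qquad\text{and}\qquad\Bigl\lfloor\bar s_j\Bigl(1-\frac{i-1+\phi}m\Bigr)^+\Bigr\rfloor .
\]
All other entries of $s$ are $0$. The servers that move to a cloud occupy as many of its points as possible. Any remaining request is served by the spare server at cost at most $1$.

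\medskip\noindent\emph{Most clouds are fully covered.}
For each leaf $t$, the map from $z$ to $x=z-\bar s+s$ is a bijection of $A_t$. Indeed, $x$ and $z$ agree on the ancestors of $t$, and the rest of $z$ is recovered from the bottom up: $z$ on the subtree of an ancestor determines $s$ on the subtrees of its siblings. In particular, $s$ on the siblings of an ancestor depends only on $t$ and on the entries of $x$ in the subtree of that ancestor. Cloud $x\in A_t$ receives $\lceil Yw(x)y\rceil$ servers, where
\[
y=y(t,x)=\kappa\,\frac{w(x-s)}{w(x)} .
\]
It is fully covered if $y\ge1$.

Choose $c_0$ so that $6nm\epsilon^2\le1/(12\ln n)$. Let $\epsilon_v\in[0,\epsilon]$ be the angle of $s_v$, and let $S=\sum_v\epsilon_v\sin\theta_v$. Only the ancestors of $t$ and their siblings at most $m$ places away contribute, which gives at most $3nm$ terms. By Taylor's formula, $|\ln(y/\kappa)-S|\le1$.

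Draw a pair $(t,x)$ with $x\in A_t$, with probability proportional to $w(x)$. Along the path to $t$, the pairs consisting of an angle and a child number are independent. Each of these angles has probabilities proportional to $e^{\cos\theta}\lfloor b(\theta)\rfloor$. Under $w$, the mean of $\sin^2\theta$ is at least $e^{-2}/2$, so under this biased law the mean of $\sin\theta$ is at least $1/40$. Hence the contribution of the ancestors to $S$ has mean $\mu\ge n\epsilon/40\ge3\ln n$.

Given $t$ and the angles of its ancestors, the other angles are independent and symmetric. Reveal the ancestors first, and then the subtrees of their siblings from the bottom up. Each $\epsilon_v$ of a sibling is then known before $\theta_v$ is revealed. So $S-\mu$ is a sum of at most $3nm$ martingale differences, each bounded by $2\epsilon$. The Azuma--Hoeffding bound gives $\E e^{\zeta(S-\mu)}\le e^{\zeta^2/(12\ln n)}$ for all real $\zeta$. With $\kappa=e^{2-\mu}$ we obtain
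\[
\Pr[y<1]\le n^{-3},\qquad\E\,y\le e^4,\qquad\kappa\le e^2n^{-3}.
\]
Thus the spare servers pay at most $n^{-3}Q$, and bringing the labeled servers from the source costs $Y\kappa D_0=O(n^{-3}Q)$. Both amounts are $O(Q/R_0)$.

\medskip\noindent\emph{The servers move slowly.}
Consider two consecutive active leaves of a server, and let $v_j$ be the ancestor of the first one at height $j$. Suppose their lowest common ancestor has height $i+1$. For $j\ge i$, the coordinates of height $j$ change by at most $1+\bar s_j/(mN_{v_j})=1+4a^j/N_{v_j}$. For $j=i$ this holds because active siblings are adjacent. The coordinates of smaller height change by at most $\bar s_{i-1}$, which we charge to $v_i$.

Call an active node $v$ of height $j$ \emph{short} if $N_v<a^j/12$. As distances are maxima over coordinates, the server pays at most $49$ per active leaf, plus $4a^j$ per short node of height $j$, plus $4ma^{j-1}$ per active node of height $j$.

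Now let the label be random, with $z-\bar s$ distributed according to $w$. Its coordinates are independent, so the active nodes form a branching process. The number of children lies between $n^2$ and $3n^2$. Its mean is at least $2n^2-1$, because $\sin(\theta+\epsilon)$ has mean $\sin\epsilon\cdot\E\cos\theta\ge0$. So for an active node $v$ of height $j$, the mean $\nu_j$ of $N_v$ is at least $a^j/2$. The ratios $k_j=\E N_v^2/\nu_j^2$ satisfy $k_0=1$ and $k_j\le k_{j-1}/n^2+3$, so $k_j\le4$. Applying Chebyshev's inequality to the children $1,\dots,n^2$, we see that $N_v\ge n^2\nu_{j-1}/2\ge a^j/12$ except with probability at most $16/n^2$.

The expected number of active nodes of height $j$ is $\nu_n/\nu_j\le2\nu_n/a^j$. Hence the expected movement of a server is at most
\[
49\nu_n+n\cdot2\nu_n\Bigl(\frac{64}{n^2}+\frac{4m}a\Bigr)=O(\nu_n).
\]
The total movement is $O(Y\kappa\nu_n)$, and by the bijection above,
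\[
Y\kappa\nu_n=Y\sum_t\sum_{x\in A_t}w(x)\,y(t,x)\le e^4Q/R_0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Join every two points $p,p'$ of the space by a new path with $2d(p,p')$ edges. The resulting graph is bipartite, has depth at most $3D_0$, and doubles all original distances. Glue infinitely many copies of it at the source, and issue independent copies of the random request sequence in one copy after another. A lazy algorithm enters a new copy only through the source and only stops at requested points, so Lemmas~\ref{lem:online} and~\ref{lem:offline} apply to each repetition. The repetitions make any additive constant negligible. By averaging over the signs, every randomized algorithm has competitive ratio $\Omega(R_0)=\Omega(n^2/\log^4n)$.

Given $D$, choose the largest odd $n$ with $3D_0\le D$, and attach a path of length $D$ to the source. Since $\log D_0=\Theta(n\log n)$, we have $n=\Theta(\log D/\log\log D)$.
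\end{proof}

\section{Open Problems}

The main question left open is the exponent of $\log\Delta$, which lies between $2$ and $12$. We have not tried to optimize the upper bound, and we conjecture that the lower bound is essentially tight. Our rounding is explicit, but the fractional algorithm is obtained by duality, and it would be valuable to have a natural or efficient one. We also do not know whether the loss in Theorem~\ref{thm:round} can be made constant, which would mean that randomization gains only a constant factor with infinitely many servers. Finally, our lower bound needs a space of very high dimension, and the right dependence on $\Delta$ for subsets of the line or the plane may well be smaller.

\end{document}
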